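\documentclass[11pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{Remark}[thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\ft}{\mathfrak t}
\newcommand{\fa}{\mathfrak a}
\newcommand{\cB}{\mathcal B}
\newcommand{\bX}{\mathbf X}
\newcommand{\bF}{\mathbf F}

\begin{document}

\title{Poincar\'e--Dulac and Birkhoff Normalization of Smooth Integrable Systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a smooth integrable vector field has a smooth Poincar\'e--Dulac normalization at an equilibrium, and that a smooth integrable Hamiltonian has a smooth Birkhoff normalization, provided that the Taylor series of the system are independent and satisfy a condition in codimension one. The eigenvalues, the resonances and the nilpotent part are arbitrary. The condition cannot be removed, even at a nonresonant elliptic point with two degrees of freedom. The proof rests on a pointwise estimate of Hartogs type for jets, and on the Jordan decomposition over a non-Archimedean ring.
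\end{abstract}

\maketitle

\section{Introduction}

By two theorems of Zung \cite{Z02,Z05}, an analytically integrable vector field, Hamiltonian or not, has a convergent normalization at each of its zeros. We prove here a counterpart of these theorems for smooth ($C^\infty$) systems. A hat denotes the Taylor series at the origin $O\in\R^n$. We write $X^s$ for the semisimple part of the linear part of a vector field $X$ at $O$, and $C$ for its center subspace, which corresponds to the eigenvalues with zero real part.

\begin{thm}\label{thm:main}
Let $X$ be a smooth vector field near $O\in\R^n$ with $X(O)=0$. Suppose that there are smooth vector fields $X_1,\dots,X_p$ and smooth functions $F_1,\dots,F_q$, with $p\geq1$ and $p+q=n$, such that:
\begin{enumerate}
\item[i)] (integrability) $X,X_1,\dots,X_p$ commute pairwise and annihilate $F_1,\dots,F_q$;
\item[ii)] (formal independence) neither $\bX=X_1\wedge\dots\wedge X_p$ nor $d\bF=dF_1\wedge\dots\wedge dF_q$ is flat at $O$;
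\item[iii)] (saturation) no irreducible series $h\in\R[[x_1,\dots,x_n]]$ divides both $\hat\bX$ and $dh\wedge d\hat\bF$.
\end{enumerate}
Then there is a smooth coordinate system near $O$ in which
\[
[X,X^s]=0 .
\]
In these coordinates every $X_i$ is tangent to $C$, and $[X^s,X_i]$ and $X^s(F_j)$ are flat along $C$. If $X,X_1,\dots,X_p$ preserve a symplectic form, the coordinates can be chosen canonical.
\end{thm}

One may take $X_1=X$, the $X_i$ need not vanish at $O$, and $d\bF=1$ if $q=0$. Condition iii) holds whenever the coefficients of $\hat\bX$ have no common factor, that is, whenever the formal singular locus has codimension at least two. It also allows singular hypersurfaces on which the first integrals remain independent. For systems integrable in the sense of Liouville, Theorem~\ref{thm:main} gives:

\begin{thm}\label{thm:ham}
Let $H,F_1,\dots,F_m$ be smooth functions in involution near $O\in\R^{2m}$, with $dH(O)=0$. Suppose that the coefficients of $d\hat F_1\wedge\dots\wedge d\hat F_m$ have greatest common divisor $1$. Then there are smooth canonical coordinates in which $\{H,H^s\}=0$, where $H^s$ is the semisimple part of the quadratic part of $H$.
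\end{thm}

The hypothesis is satisfied as soon as the lowest-degree homogeneous parts of the $F_j-F_j(O)$ satisfy it. A degenerate example is the $1:-2$ resonance $F_1=|z_1|^2-2|z_2|^2$, $F_2=\operatorname{Re}(z_1^2z_2)$, or its product with a saddle.

In the analytic category nothing like condition iii) is needed. For smooth systems it cannot be dropped, even in the nonresonant situation of Ito's theorem \cite{Ito}. Put $I_j=(x_j^2+y_j^2)/2$ on $\R^4$.

\begin{thm}\label{thm:counter}
For every irrational $\alpha>0$ there are smooth functions $H,G$ in involution on $\R^4$, with independent Taylor series
\[
\hat H=I_1+\alpha I_2+(I_1-I_2)^2,\qquad \hat G=(I_1-I_2)^2,
\]
such that the Hamiltonian vector field of $H$ has no smooth normalization at $O$, canonical or not.
\end{thm}

When $X$ has no eigenvalue on the imaginary axis, a smooth normalization exists without any integrability, by the Sternberg--Chen theorem \cite{Chen,Sternberg}. Otherwise the general theory gives only finitely differentiable normal forms in the hyperbolic directions \cite{Takens}, and there may be no smooth center manifold \cite{vS}. For integrable systems, the smooth results that we know of mostly concern nondegenerate singular points. They include Eliasson's theorem \cite{El,MZ}, and the theorems for systems of type $(p,q)=(n,0)$ \cite{Z15}, for systems of type $(1,n-1)$ \cite{Z17}, and for weakly hyperbolic systems \cite{Jiang}. Among degenerate singularities, parabolic orbits were shown to admit a smooth circle action by Kudryavtseva and Martynchuk \cite{KM}.

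The paper \cite{Z17} was our starting point. From it and from \cite{Z02,Z05} we borrow the view of a normalization as a torus action, and the idea of closing almost periodic orbits by means of the first integrals. The analytic proofs end with a holomorphic extension across the singular locus. We replace this step by an estimate on jets (Lemma~\ref{lem:estimate}). They also reach the hyperbolic directions through complex time, which is not available to us. Instead we construct a smooth center manifold out of zeros of linear combinations of the $X_i$ (Proposition~\ref{prop:hyp}).

Section~\ref{sec:prelim} contains the division lemmas and a version of the Sternberg--Chen theorem. Theorem~\ref{thm:main} is proved in Section~\ref{sec:proof}. In Section~\ref{sec:role} we show that condition iii) is automatic for the types $(n,0)$ and $(1,n-1)$, which settles in passing the conjecture made in \cite{Z17}. We then prove Theorem~\ref{thm:counter}, and show that the flat terms in Theorem~\ref{thm:main} cannot always be removed.

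\section{Preliminary results}\label{sec:prelim}

Conditions i)--iii) are assumed in Sections~\ref{sec:prelim} and~\ref{sec:proof}. For a $p$-tuple $a$ of constants or functions we put $Y_a=\sum a_iX_i$. A function or tensor field is \emph{invariant} if every $X_i$ preserves it. A \emph{symmetry} is a vector field, smooth or formal, which commutes with every $X_i$ and annihilates every $F_j$.

\subsection{The formal torus}\label{sub:torus}
A formal vector field $Y$ vanishing at a point has a semisimple part. This is a formally linearizable vector field which acts on each space of jets of tensor fields as the semisimple part of the operator $\mathcal L_Y$. It therefore preserves every formal tensor field that $Y$ preserves. By Borel's lemma we may choose smooth coordinates in which the semisimple part of $\hat X$ is the linear field $X^s$.

Write $X^s=\sum\lambda_jz_j\partial_{z_j}$ in complex linear coordinates which are permuted by conjugation. As in \cite{Z02}, let $\ft$ be the space of real vector fields $\sum\gamma_jz_j\partial_{z_j}$ such that the $\gamma_j$ satisfy every linear relation with integer coefficients satisfied by the $\lambda_j$. A monomial tensor preserved by $X^s$ is preserved by $\ft$, so $\ft$ consists of formal symmetries.

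We have $\ft=\ft_e\oplus\ft_h$, where the $\gamma_j$ are imaginary in $\ft_e$ and real in $\ft_h$. The space $\ft_e$ is defined by rational equations, so it generates a compact torus $\T$. The space $\ft_h$ contains
\[
Z=\sum(\operatorname{Re}\lambda_j)\,z_j\partial_{z_j},
\]
whose zero set is $C$. An integer relation among the numbers $\operatorname{Re}\lambda_j=(\lambda_j+\bar\lambda_j)/2$ is a relation among the $\lambda_j$. Hence a monomial tensor preserved by $Z$ is preserved by all of $\ft_h$.

We will use the following observation several times.

\begin{lem}\label{lem:freeze}
If $b$ is a $p$-tuple of invariant functions vanishing at $x$, then $DY_b(x)^2=0$. Consequently, if $a$ is invariant, $Y_a(x)=0$ and $c=a(x)$, then $Y_c(x)=0$, and $Y_c$ and $Y_a$ have the same eigenvalues and the same semisimple part at $x$.
\end{lem}

\begin{proof}
We have $DY_b(x)=\sum X_i(x)\otimes db_i(x)$ and $db_i(X_k)=0$. For the second assertion, $Y_c=Y_a+Y_{c-a}$ and the two terms commute.
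\end{proof}

\subsection{Division of symmetries}
Let $U$ be a small closed ball centered at $O$, and let $K\supset\R$ be a field. A \emph{$K$-point} of $U$ is a homomorphism of $\R$-algebras $\pi\colon C^\infty(U)\to K$. Evaluation at an ordinary point is an example, and others will appear in Section~\ref{sub:hyp}. The \emph{expansion} of a function $g$ at $\pi$ is $\sum\pi(\partial^\alpha g)z^\alpha/\alpha!\in K[[z_1,\dots,z_n]]$. Expansion respects products and derivatives, so we can speak of formal symmetries at $\pi$. We use the same letter for an object and for its expansion.

\begin{lem}\label{lem:division}
If $U$ is small enough, there are $f_1,f_2\in C^\infty(U)$, with $\hat f_1,\hat f_2$ non-zero and coprime, and linear differential operators $L_1,L_2$ with smooth coefficients, which have the following property. At every $K$-point, every formal symmetry $W$ equals $Y_a$ for a unique $a\in K[[z]]^p$. This $a$ is invariant, and
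\begin{equation}\label{eq:division}
f_1a=L_1W,\qquad f_2a=L_2W .
\end{equation}
\end{lem}

\begin{proof}
By ii), some derivative of some coefficient of $\bX$ is invertible in $C^\infty(U)$, and likewise for $d\bF$. So $\bX$ and $d\bF$ have non-zero expansions at every $K$-point. Over the fraction field of $K[[z]]$, the $X_i$ then form a basis of the vector fields which annihilate the $F_j$. Thus $W=Y_a$ for a unique tuple $a$ of fractions. The relations $[X_i,W]=0$ give $X_i(a)=0$, and therefore $V(a)=0$ for every vector field $V$ which annihilates the $F_j$.

Let $J$ be the ideal of all $f\in C^\infty(U)$ for which there is a linear differential operator $L$ such that $fa=LW$ at all $K$-points and for all $W$. By Cramer's rule, $J$ contains the coefficients of $\bX$. It is stable under every smooth $V$ which annihilates the $F_j$, because $V(f)a=V(fa)$. This applies to the fields $V_I$, $|I|=p-1$, defined by
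\[
V_I(g)\,dx_1\wedge\dots\wedge dx_n=dg\wedge d\bF\wedge dx_I .
\]
The Taylor series at $O$ of the elements of $J$ form a non-zero ideal $\hat J$. Suppose that an irreducible $h$ divides all of them. Choose $h^mg\in\hat J$ with $h\nmid g$ and $m\geq1$ minimal. Since $h^m$ divides $V_I(h^mg)$, we see that $h$ divides $V_I(h)$ for every $I$. So $h$ divides both $dh\wedge d\hat\bF$ and $\hat\bX$, contrary to iii). Now take any non-flat $f_1\in J$. By prime avoidance there is a non-flat $f_2\in J$ such that $\hat f_2$ is divisible by no prime factor of $\hat f_1$.

As $K[[z]]$ is factorial, it remains to show that the expansions of $f_1,f_2$ are coprime at every $K$-point, once $U$ is shrunk. This is clear if $f_1(O)\ne0$ or $f_2(O)\neq0$. Otherwise choose linear forms $\ell_3,\dots,\ell_n$ such that the ideal $\mathfrak q=(f_1,f_2,\ell_3(z),\dots,\ell_n(z))$ has finite codimension $m$ at $O$. The inequality
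\[
\dim K[[z]]/\bigl(\mathfrak q+(z)^{m+1}\bigr)\leq m
\]
follows from the non-vanishing of a minor built from finitely many derivatives of $f_1,f_2$. It therefore holds at all $K$-points of a small $U$, and Nakayama's lemma gives $(z)^m\subset\mathfrak q$ there. A common factor of $f_1,f_2$ would put $\mathfrak q$ inside a proper ideal with $n-1$ generators, contradicting Krull's height theorem.
\end{proof}

The equations \eqref{eq:division} control $a$ uniformly, even near the common zeros of $f_1$ and $f_2$. For a real formal series $s$, let $|s|_k$ be the largest absolute value of its coefficients of degree at most $k$.

\begin{lem}\label{lem:estimate}
Let $f_1,f_2$ be smooth functions with $\hat f_1,\hat f_2$ coprime. There are a neighborhood $U$ of $O$, an integer $N$ and constants $M_k$ such that
\[
|s|_k\leq M_k\bigl(|f_1s|_{k+N}+|f_2s|_{k+N}\bigr)
\]
for every $k\geq0$, every $x\in U$ and every formal series $s$ at $x$.
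\end{lem}

\begin{proof}
We may assume that $f_1(O)=f_2(O)=0$, the other case being obvious. Let $\mathcal P_N=\R[[z]]/(z)^{N+1}$, and let $\mathcal H_N\subset\mathcal P_N$ be the space of homogeneous polynomials of degree $N$. Using expansions at $x$, define
\[
\Theta_x\colon\mathcal P_N^2\to\mathcal P_N,\qquad \Theta_x(u_1,u_2)=u_1f_1+u_2f_2 .
\]
The ring $\R[[z]]/(\hat f_1,\hat f_2)$ has dimension $n-2$, so $\dim\operatorname{coker}\Theta_O=O(N^{n-2})$ by the Hilbert--Samuel theorem. Since $\dim\mathcal H_N$ grows like $N^{n-1}$, we can fix $N$ with $\dim\mathcal H_N>\dim\operatorname{coker}\Theta_O$.

Let $E$ be a complement of $\ker\Theta_O$. For $x$ near $O$ the map $\Theta_x|_E$ is injective, with uniformly bounded inverse. By counting dimensions, $\Theta_x(E)\cap\mathcal H_N\neq0$. So there are polynomials $u_1,u_2$ of degree at most $N$, bounded uniformly in $x$, such that
\[
g=u_1f_1+u_2f_2=P+(\text{terms of degree}>N),\qquad P\in\mathcal H_N,\quad |P|_N=1 .
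\]
Denoting homogeneous components by superscripts, we have
\[
P\,s^{(k)}=(gs)^{(N+k)}-\sum_{j<k}g^{(N+k-j)}s^{(j)} .
\]
Multiplication by $P$ is injective on $\mathcal H_k$, and uniformly so, because $P$ ranges over a compact set. The estimate follows by induction on $k$.
\end{proof}

\subsection{Removal of flat terms}
The next lemma is a known form of the Sternberg--Chen theorem along a center manifold; see \cite{BK,Bon} for results of this kind. We include a proof of the version that we need.

\begin{lem}\label{lem:flat}
Let $X_0$ be a smooth vector field which vanishes at $O$, has the same linear part as $X$, and commutes with $\ft$. Let $R$ be a $\T$-invariant vector field which is flat along $C$. Then $\psi^*(X_0+R)=X_0$ for a $\T$-equivariant local diffeomorphism $\psi$ such that $\psi-\mathrm{id}$ is flat along $C$. If $X_0$, $R$ and $\T$ preserve a constant symplectic form, $\psi$ can be chosen symplectic.
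\end{lem}

\begin{proof}
Write $x=(w,v^+,v^-)$ according to the zero, positive and negative eigenvalues of $Z$. A component $u$ of $X_0$ with eigenvalue $\mu>0$ satisfies $Z(u)=\mu u$. The forward $Z$-orbits in $\{v^+=0\}$ stay near $O$, so $u$ vanishes on this subspace.

Suppose first that $R$ is flat along $\{v^+=0\}$, and put $X_\theta=X_0+\theta R$ for $0\leq\theta\leq1$. Multiply the nonlinear part of $X_0$, and also $R$, by a cut-off function with small support. The flow $\phi_\theta^t$ of $X_\theta$ is then complete, and for a suitable norm and some $\kappa>0$,
\[
|v^+(\phi^t_\theta(x))|\leq e^{\kappa t}|v^+(x)|\qquad(t\leq0).
\]
Each derivative of $\phi_\theta^t$ in $(x,\theta)$ grows at most exponentially in $|t|$, and so does $(D\phi_\theta^t)^{-1}$. Each derivative of $R$ at $\phi^t_\theta(x)$ is $O(e^{m\kappa t}|v^+|^m)$ for every $m$. Hence
\[
W_\theta=\int_{-\infty}^0(\phi_\theta^t)^*R\,dt
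\]
is smooth, is flat along $\{v^+=0\}$, and satisfies $[X_\theta,W_\theta]=R$. In the symplectic case, $R$ has a Hamiltonian $r$ near $O$ which is flat along $\{v^+=0\}$. We cut off $r$, and take for $W_\theta$ the Hamiltonian vector field of $\int_{-\infty}^0r\circ\phi^t_\theta\,dt$. It satisfies the same equation near $O$. In both cases we average $W_\theta$ over $\T$. The isotopy $\psi_\theta$ which it generates satisfies $\frac{d}{d\theta}\psi_\theta^*X_\theta=0$, and $\psi=\psi_1$ is the required map.

In general, put $v=(v^+,v^-)$ and use $\T$-invariant Euclidean norms. Let $\beta$ be a smooth function equal to $0$ on $[0,\frac13]$ and to $1$ on $[\frac23,1]$. Write $R=R_1+R_2$ with $R_1=\beta(|v^+|^2/|v|^2)R$; in the symplectic case, split the Hamiltonian in this way. Then $R_1$ is smooth and flat along $\{v^+=0\}$, so the first case gives $\psi$ with $\psi^*(X_0+R)=X_0+\psi^*R_2$. Since $\psi(x)-x=O(|v|^2)$, the field $\psi^*R_2$ vanishes on $\{|v^+|^2\geq\frac34|v|^2\}$ near $O$. It is also flat along $C$, hence flat along $\{v^-=0\}$. We remove it by the first case, with time reversed.
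\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

We realize the two summands of $\ft$ separately, and then combine the results.

\subsection{The hyperbolic part}\label{sub:hyp}
After a linear change of coordinates, $Z=\sum\mu_jx_j\partial_{x_j}$ with real $\mu_j$. Let $\Lambda=\operatorname{diag}(\mu_j)$, and write $x=(w,v)$, where $C=\{v=0\}$.

\begin{prop}\label{prop:hyp}
There are smooth coordinates $y$, with $y-x$ flat at $O$, such that the Lie derivative of every smooth invariant tensor field along $\sum\mu_jy_j\partial_{y_j}$ is flat along the zero set of this vector field. If the linear torus $\T$ preserves the $X_i$, the map $y$ can be chosen $\T$-equivariant.
\end{prop}

We will need the semisimple part of a vector field at a point where it only almost vanishes. For this we use Robinson's asymptotic numbers \cite{LR}, whose definition we recall. Fix a free ultrafilter on $\mathbb N$ and a sequence of positive numbers $\rho_\nu\to0$. Estimates on sequences are understood to hold on a set of indices belonging to the ultrafilter. A real sequence is \emph{moderate} if it is $O(\rho_\nu^{-m})$ for some $m$, and \emph{negligible} if it is $O(\rho_\nu^m)$ for every $m$. Moderate sequences modulo negligible ones form a field $K$.

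The classes of bounded sequences form a local subring $A\subset K$. Its maximal ideal $\mathfrak m$ consists of the sequences with limit $0$, and $A/\mathfrak m=\R$. Let $\rho\in\mathfrak m$ be the class of $(\rho_\nu)$. The ring $A$ is $\rho$-adically separated and complete: a series $\sum_{m\geq1}b_m$ with $b_m\in\rho^mA$ is summed termwise, after choosing representatives with $|b_{m,\nu}|\leq\rho_\nu^{m-1}$ for all $\nu$. Put
\[
\cB=A[[z_1,\dots,z_n]],\qquad \fa=(\rho,z_1,\dots,z_n),\qquad\text{so that}\quad\cB=\varprojlim\cB/\fa^m .
\]
A sequence $x_\nu\in U$ defines a $K$-point, at which smooth functions have their expansions in $\cB$. By Taylor's formula, the value of the expansion of $g$ at $\zeta\in(\rho A)^n$ is the class of $g(x_\nu+\zeta_\nu)$.

Below, \emph{diagonalizable} means annihilated by a polynomial with simple real roots, and $\chi$ denotes the characteristic polynomial.

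\begin{lem}\label{lem:jordan}
Let $Y$ be a vector field with coefficients in $\fa$ such that $\chi(DY(0))\equiv\chi(\Lambda)$ modulo $\rho$.
\begin{enumerate}
\item[a)] There is a unique vector field $S$ with coefficients in $\fa$ which commutes with $Y$ and such that, on each $\cB/\fa^m$, $S$ is diagonalizable and $Y-S$ is nilpotent. It preserves every function and every vector field over $\cB$ that $Y$ preserves.
\item[b)] Let $\epsilon\in\mathfrak m$ and $M=\cB/(\epsilon\cB+\fa^m)$. Let $S'$ be a vector field with coefficients in $\fa$ which is diagonalizable on $M$ and commutes with $Y$ on $M$. If, after reduction of the coefficients modulo $\mathfrak m$, $S'$ is the semisimple part of $Y$, then $S'=S$ on $M$.
\end{enumerate}
\end{lem}

\begin{proof}
a) The derivation $Y$ preserves each $\fa^m$ and is zero on $\cB/\fa$. On $\fa/\fa^2$ it annihilates $\rho$, and modulo $\rho$ it acts by the matrix $DY(0)$. By the Cayley--Hamilton theorem it is annihilated on $\fa/\fa^2$ by the polynomial $t\,\chi(\Lambda)(t)$. Products of generalized eigenvectors of a derivation are generalized eigenvectors. So on each $\fa^k/\fa^{k+1}$, and hence on $\cB/\fa^m$, the operator $Y$ is annihilated by a polynomial with real roots.

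The generalized eigenspaces of $Y$ form a grading of the algebra $\cB/\fa^m$. The semisimple part of $Y$ on $\cB/\fa^m$ is therefore a derivation, and it is a real polynomial in $Y$. These derivations are compatible as $m$ varies. Their limit is a continuous $A$-linear derivation of $\cB$, that is, a vector field $S$. Clearly $Y(g)=0$ implies $S(g)=0$. A vector field commuting with $Y$ induces maps $\cB/\fa^{m+1}\to\cB/\fa^m$ which respect the generalized eigenspaces, so it commutes with $S$.

b) On $M$, $S'$ commutes with $S$, so $S'-S$ is diagonalizable. It vanishes on $M/\mathfrak mM$. An eigenspace $M_\lambda$ with $\lambda\neq0$ is a direct summand of the finitely generated $A$-module $M$, and satisfies $M_\lambda=\mathfrak mM_\lambda$. By Nakayama's lemma it is zero.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:hyp}]
By Lemma~\ref{lem:division}, $Z=Y_{\hat a}$ formally at $O$. Put $c_0=\hat a(O)$. By Lemma~\ref{lem:freeze}, $Z$ is the semisimple part of $\hat Y_{c_0}$, and $DY_{c_0}(O)=\Lambda+\mathcal N$ with $\mathcal N$ nilpotent and commuting with $\Lambda$. Let $B\subset\R^p$ be a small closed ball centered at $c_0$, and put
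\[
e(x,c)=|Y_c(x)|+\bigl|\chi(DY_c(x))-\chi(\Lambda)\bigr|,\qquad \Gamma=\{(x,c)\in U\times B: e(x,c)=0\}.
\]
Let $\Sigma\subset U$ be the projection of $\Gamma$. It will turn out to be a smooth center manifold.

For $(x,c)\in\Gamma$, let $Z_x$ be the formal semisimple part of $Y_c$ at $x$. It preserves every invariant tensor field. Its linear part $\Lambda_x$ is a fixed polynomial in $DY_c(x)$, so it is close to $\Lambda$. The field $Z_x$ does not depend on $c$. Indeed, two choices of $c$ give commuting semisimple fields. Their difference is semisimple, and its eigenvalues are small numbers of the form $\mu_i-\mu_j$, hence zero.

\smallskip
\emph{Step 1: $\Sigma$ lies in a Lipschitz graph.} Let $x\in\Sigma$ and $(x',c')\in U\times B$. Since $[Z_x,Y_{c'}]=0$, we have $\Lambda_xY_{c'}(x)=0$. Therefore
\[
\Lambda_xY_{c'}(x')=\Lambda_x\bigl(Y_{c'}(x')-Y_{c'}(x)\bigr)=\bigl(\Lambda(\Lambda+\mathcal N)+\mathcal E\bigr)(x'-x),
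\]
where the matrix $\mathcal E$ is small when $U$ and $B$ are. The matrix $\Lambda(\Lambda+\mathcal N)$ is zero on the $w$-space and invertible on the $v$-space. Thus
\begin{equation}\label{eq:graph}
|v'-v|\leq|w'-w|+\mathrm{const}\,|Y_{c'}(x')| .
\end{equation}
In particular $|v'-v|\leq|w'-w|$ for $x,x'\in\Sigma$.

\smallskip
\emph{Step 2: there is a point of $\Sigma$ over every small $w$.} Consider the minimum of $e$ on the compact set
\[
D_w=\{((w,v),c): |v|\leq|w|^{1/2},\ |c-c_0|\leq|w|^{1/2}\}.
\]
Suppose that for some sequence $w_\nu\to0$ this minimum is a positive number $\rho_\nu$, attained at $(x_\nu,c_\nu)$. We will find points of $D_{w_\nu}$ at which $e$ is smaller.

We have $\rho_\nu\leq e((w_\nu,0),c_0)=O(|w_\nu|)$. By \eqref{eq:graph} with $x=O$, also $x_\nu=O(|w_\nu|)$. Form $A$ and $\cB$ from $(\rho_\nu)$, and let $\epsilon\in\mathfrak m$ be the class of $(|w_\nu|)$. Then $\rho\in\epsilon A$, and the expansion of a smooth function $g$ at the $K$-point $(x_\nu)$ is congruent to $\hat g$ modulo $\epsilon$.

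Let $c\in A^p$ be the class of $(c_\nu)$. Lemma~\ref{lem:jordan} applies to $Y=Y_c$ and gives a symmetry $S$. The field $Z=\sum\mu_jz_j\partial_{z_j}$ commutes with $Y$ modulo $\epsilon$, and $Y$ reduces to $\hat Y_{c_0}$ modulo $\mathfrak m$. Part b) of the lemma, applied for all $m$, gives
\[
S\equiv Z\pmod{\epsilon}.
\]
By Lemma~\ref{lem:division}, $S=Y_a$ with $a\in K[[z]]^p$. Comparing \eqref{eq:division} for $S$ with \eqref{eq:division} for $Z$ at $O$, we find that $f_1(a-\hat a)$ and $f_2(a-\hat a)$ belong to $\epsilon\cB^p$. Choose representatives of the coefficients of $a-\hat a$, and apply Lemma~\ref{lem:estimate} at each $x_\nu$. The result is
\begin{equation}\label{eq:integral}
a-\hat a\in\epsilon\cB^p .
\end{equation}

Next we find a zero of $S$. Let $\eta_j\in\fa$ be the limit over $m$ of the components of $z_j$ in the $\mu_j$-eigenspace of $S$ on $\cB/\fa^m$. Then $\eta\equiv z$ modulo $\epsilon$, so $D\eta$ is invertible over $\cB$, and
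\[
D\eta\cdot S=\Lambda\eta .
\]
Since $\eta(0)\in(\rho A)^n$, Hensel's lemma gives a point $\zeta\in(\rho A)^n$, with zero $w$-components, at which the $v$-components of $\eta$ vanish. Then $S(\zeta)=0$, and $DS(\zeta)$ is conjugate to $\Lambda$.

By \eqref{eq:integral}, $c'=a(\zeta)$ is well defined and $c'\equiv c_0$ modulo $\epsilon$. The computation of Lemma~\ref{lem:freeze}, made over $K$, shows that $Y_{c'}(\zeta)=0$ and $\chi(DY_{c'}(\zeta))=\chi(\Lambda)$. This means that $e(x_\nu+\zeta_\nu,c'_\nu)$ is negligible. On the other hand $x_\nu+\zeta_\nu$ lies over $w_\nu$, and both $x_\nu+\zeta_\nu$ and $c'_\nu-c_0$ are $O(|w_\nu|)$. So for some $\nu$ we have a point of $D_{w_\nu}$ at which $e<\rho_\nu$. This is a contradiction.

\smallskip
\emph{Step 3: the jets $Z_x$ are compatible.} Fix $x\in\Sigma$. By Borel's lemma there is a smooth vector field $S'$ which has Taylor series $Z_x$ at $x$ and is linear and diagonal in some smooth coordinates centered at $x$. We claim that for every multi-index $\alpha$,
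\begin{equation}\label{eq:compat}
\partial^\alpha Z_{x'}(x')-\partial^\alpha S'(x')=O(|x'-x|^2)\qquad\text{as }x'\to x\text{ in }\Sigma .
\end{equation}
If not, take $(x_\nu,c_\nu)\in\Gamma$ with $x_\nu\to x$ along which the quotient by $|x_\nu-x|^2$ tends to infinity. We may assume that $c_\nu\to c_\infty$, and then $(x,c_\infty)\in\Gamma$. Form $A$ and $\cB$ from $\rho_\nu=|x_\nu-x|$, expand at $(x_\nu)$, and apply Lemma~\ref{lem:jordan} to $Y=Y_c$, where $c$ is the class of $(c_\nu)$.

On jets of a given order, $Z_{x_\nu}$ is a polynomial in $Y_{c_\nu}$ which does not depend on $\nu$. By uniqueness, $S$ is the class of the sequence $(Z_{x_\nu})$. Functions which are flat at $x$ have zero expansion, so $S'$ commutes with $Y$. The field $S'$ has coefficients in $\fa$. It is diagonalizable on $\cB/\fa^m$, because the monomials in its linearizing coordinates generate this $A$-module. Modulo $\mathfrak m$ it reduces to $Z_x$, which is the semisimple part of $Y_{c_\infty}$ at $x$. Part b) of the lemma, with $\epsilon=0$, gives $S'=S$. So the left side of \eqref{eq:compat} is negligible along $(x_\nu)$, a contradiction.

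\smallskip
\emph{Step 4: smoothness.} By Steps 1 and 2, near $O$ the set $\Sigma$ is the graph of a Lipschitz map $v=\varphi(w)$. Put $u_\alpha(w)=\partial^\alpha Z_x(x)$ for $x=(w,\varphi(w))$. By \eqref{eq:compat}, as $w'\to w$,
\begin{equation}\label{eq:whitney}
u_\alpha(w')=u_\alpha(w)+\sum_ju_{\alpha+e_j}(w)(x'_j-x_j)+O(|w'-w|^2).
\end{equation}
For $\alpha=0$ this reads $\Lambda_x(x'-x)=O(|w'-w|^2)$. The $vv$-block of $\Lambda_x$ is invertible, so $\varphi$ is differentiable, with $D\varphi=-(\Lambda_x^{vv})^{-1}\Lambda_x^{vw}$. Then \eqref{eq:whitney} shows that every $u_\alpha$ is differentiable, and that its derivative is a smooth function of finitely many $u_\beta$. By induction, $\varphi$ and all the $u_\alpha$ are smooth.

Thus $(Z_x)$ is a smooth family of jets along the smooth submanifold $\Sigma$, and by \eqref{eq:whitney} it is compatible with differentiation along $\Sigma$. Borel's lemma with parameters gives a smooth vector field $\tilde Z$ whose Taylor series at each $x\in\Sigma$ near $O$ is $Z_x$. The Lie derivative along $\tilde Z$ of any invariant tensor field is flat along $\Sigma$.

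\smallskip
\emph{Step 5: the coordinates.} Let $\mathcal I$ be the ideal of functions vanishing on $\Sigma$. At each $x\in\Sigma$, the formal zero set of $Z_x$ is a formal submanifold which contains $\Sigma$ and has the same dimension, so the two coincide. Hence $\tilde Z$ is diagonalizable on $C^\infty/\mathcal I^m$, and its eigenvalues are sums of fewer than $m$ of the $\mu_j$; this is checked on Taylor series at the points of $\Sigma$.

The components of $x_j$ in the $\mu_j$-eigenspaces are compatible as $m$ varies. Realize them by a smooth function $y_j$. Then $\tilde Z(y_j)-\mu_jy_j$ is flat along $\Sigma$, and $y_j-x_j$ is flat at $O$ because $Z_O=Z$. So $\Sigma$ is the zero set of $\sum\mu_jy_j\partial_{y_j}$, and this field differs from $\tilde Z$ by a term which is flat along $\Sigma$.

Finally, suppose that $\T$ preserves the $X_i$. Then it preserves the germ of $\Sigma$ and the family $(Z_x)$. It also commutes with $\Lambda$. We may therefore replace $y$ by $\int_\T g^{-1}\circ y\circ g\,dg$.
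\end{proof}

\subsection{The elliptic part}

\begin{prop}\label{prop:ell}
Let $E\in\ft_e$ have a flow of period $1$. There is a $p$-tuple $\tau$ of smooth invariant functions near $O$ such that $Y_\tau$ has Taylor series $E$, has a flow of period $1$, and preserves every smooth invariant tensor field.
\end{prop}

\begin{proof}
By Lemma~\ref{lem:division} and Borel's lemma, there is a smooth tuple $\tau^0$ such that $Y_{\tau^0}-E$ and all $X_i(\tau^0)$ are flat at $O$. Put $t_0=\tau^0(O)$. For $t\in\R^p$, let $\Phi_t$ be the time-one map of $Y_t$. Since $Y_{t_0}(O)=0$, we can choose $U$, and an open ball $B$ of small radius $r$ centered at $t_0$, so that $\Phi_t$ is defined on $U$ and $\Phi_{t+s}=\Phi_s\circ\Phi_t$ for $t\in B$ and $|s|\leq2r$.

The time-one map of $Y_{\tau^0}$ is the identity up to a flat term. Along the orbit of $x$, during this time, $\tau^0$ varies by $O(|x|^m)$ for every $m$. By Gronwall's inequality,
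\begin{equation}\label{eq:almost}
\Phi_{\tau^0(x)}(x)-x\quad\text{is flat at }O .
\end{equation}

Let $\Delta$ be the product of a non-flat coefficient of $\bX$ and a non-flat coefficient of $d\bF$, and let $d$ be its order at $O$. After shrinking $U$, there is a non-empty open set $\Xi=-\Xi$ of unit vectors such that $\partial_\xi^d\Delta\neq0$ on $U$ for all $\xi\in\Xi$. Call a line \emph{admissible} if its direction lies in $\Xi$. On such a line $\Delta$ has at most $d$ zeros, each of order at most $d$. Let $\Omega$ be the set of interior points of $U$ where $\Delta\ne0$. Let $\Omega'$ be the set of $x\in\Omega$ such that $\Phi_t(x)=x$ for some $t\in B$.

\smallskip
\emph{Step 1: the period has bounded derivatives.} We have
\[
\Phi_s(x)-x=\Bigl(\int_0^1D\Phi_{us}(x)\,du\Bigr)Y_s(x),
\]
which is non-zero for $x\in\Omega$ and $0<|s|\leq2r$. So for $x\in\Omega'$ the period $t\in B$ is unique. Denote it by $\tau(x)$.

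Let $x\in\Omega'$ and $t=\tau(x)$. Near $x$ there are coordinates $(\theta,F)$ with $X_i=\partial_{\theta_i}$. As $\Phi_t$ preserves the $X_i$ and the $F_j$, it has the form $(\theta,F)\mapsto(\theta+b(F),F)$, where $b$ vanishes at $x$. Hence $\Omega'$ is open, and $\tau=t-b$ is smooth and invariant near $x$.

Moreover $\Phi_t$ is the time-one map of the symmetry $Y_b$, which is nilpotent on jets at $x$ by Lemma~\ref{lem:freeze}. On each space of jets of tensor fields at $x$ we therefore have
\begin{equation}\label{eq:log}
\mathcal L_{Y_b}=\log\Phi_t^*,
\end{equation}
where the logarithm is a polynomial of fixed degree. It follows that the jets of $Y_b$ at $x$ are bounded independently of $x$. By Lemmas~\ref{lem:division} and~\ref{lem:estimate}, so are the jets of $b$. Thus \emph{every derivative of $\tau$ is bounded on $\Omega'$}.

\smallskip
\emph{Step 2: closing orbits.} Let $x\in\Omega$ and $\delta=|\Delta(x)|$. We claim that, for some $\kappa>0$ independent of $x$,
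\begin{equation}\label{eq:closing}
F(x')=F(x),\ |x'-x|\leq\kappa\delta^2\ \Longrightarrow\ x'=\Phi_s(x)\text{ with }|s|\leq\mathrm{const}\,|x'-x|/\delta .
\end{equation}
Consider the map $(s,\eta)\mapsto\Phi_s(x+\eta)$, where $\eta$ is orthogonal to the space $\ker dF(x)$ spanned by the $X_i(x)$. Its second derivatives are bounded, and the inverse of its differential at $0$ has norm $O(1/\delta)$. By the inverse function theorem, $x'=\Phi_s(x+\eta)$ with $|s|+|\eta|\leq\mathrm{const}\,|x'-x|/\delta$. Then $F(x+\eta)=F(x)$, so
\[
\delta|\eta|\leq\mathrm{const}\,|dF(x)\eta|\leq\mathrm{const}\,|\eta|^2 .
\]
For small $\kappa$ this forces $\eta=0$, and the claim follows.

\smallskip
\emph{Step 3: continuation along lines.} Let $\gamma(u)=x+u\xi$ be an admissible line through an interior point $x$ of $U$. Suppose that $\sigma(u)\in B$ is smooth and that $\Phi_{\sigma(u)}(\gamma(u))-\gamma(u)$ is flat at $u=0$. Since $|\Delta(\gamma(u))|\geq\mathrm{const}\,|u|^d$, \eqref{eq:closing} shows that $\gamma(u)\in\Omega'$ for small $u\neq0$, and that $\tau(\gamma(u))-\sigma(u)=O(|u|^m)$ for every $m$. By Step 1, $\tau\circ\gamma$ then extends smoothly across $u=0$, with the same Taylor series as $\sigma$.

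We use this in two ways. First, by \eqref{eq:almost}, it applies at $x=O$ with $\sigma=\tau^0\circ\gamma$. So an admissible line through $O$ contains points $x_0\in\Omega'$ arbitrarily close to $O$, with $\tau(x_0)$ arbitrarily close to $t_0$.

Second, suppose that $\gamma(u)\in\Omega'$ and $|\tau(\gamma(u))-t_0|\leq r/2$ for small $u<0$. By Step 1, $\tau\circ\gamma$ extends from $u<0$ to a smooth function $\sigma$, which satisfies the above hypothesis. Hence $\tau$ continues smoothly along every admissible segment, through the zeros of $\Delta$, for as long as $|\tau-t_0|\leq r/2$.

Choose $x_0$ as above with $|\tau(x_0)-t_0|+2|x_0|\sup|d\tau|<r/2$. If $U'$ is a sufficiently small open ball centered at $O$, the segments from $x_0$ to the points of $U'$ are admissible and have length at most $2|x_0|$. Therefore $\Omega\cap U'\subset\Omega'$, and $|\tau-t_0|\leq r/2$ on $\Omega\cap U'$.

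\smallskip
\emph{Step 4: conclusion.} On every admissible line in $U'$, $\tau$ extends to a smooth function, whose derivatives are bounded independently of the line. By Fubini's theorem, the distributions $\partial_\xi^k\tau$ lie in $L^\infty(U')$ for all $k$ and all $\xi\in\Xi$. If $\xi_1,\dots,\xi_n\in\Xi$ is a basis, the operators $\sum\partial_{\xi_i}^{2k}$ are elliptic. So $\tau$ extends smoothly to $U'$. It has the same Taylor series at $O$ as $\tau^0$, because this is true along an open set of lines through $O$.

By density, $X_i(\tau)=0$ and $\Phi_{\tau(x)}(x)=x$ on $U'$. Thus the flow of $Y_\tau$ has period $1$ near $O$. An invariant tensor field is preserved by $Y_t$ and by $\Phi_t$. By \eqref{eq:log}, its Lie derivative along $Y_\tau=Y_t-Y_b$ vanishes at the points of $\Omega$ near $O$, and hence everywhere near $O$.
\end{proof}

\subsection{End of the proof}\label{sub:end}
Start from the coordinates of Section~\ref{sub:torus}, and apply Proposition~\ref{prop:ell} to a basis of the integral lattice of $\T$. The resulting fields commute, because their coefficients are invariant. They generate a smooth local action of $\T$ which preserves all invariant tensor fields, and whose Taylor series is the linear action. Bochner's map $\int_\T Dg(O)^{-1}\circ g\,dg$ linearizes this action and equals the identity up to a flat term. So $Z$ remains a formal symmetry, and we can apply Proposition~\ref{prop:hyp}. We obtain coordinates with the following property:
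\begin{itemize}
\item[$(*)$] every invariant tensor field is preserved by the linear torus $\T$, and its Lie derivative along $Z$ is flat along $C$.
\end{itemize}
Note that a vector field $V$ is tangent to $C$ whenever $[Z,V]$ vanishes on $C$.

Apply $(*)$ to $X$. The Taylor series of $X$ in $v$, whose coefficients are smooth functions of $w$, contains only monomial fields $v^\alpha\partial_{x_j}$ which commute with $Z$. By Dickson's lemma, the $Z$-invariant monomials in $v$ are generated by finitely many of them, $Q=(Q_1,\dots,Q_l)$. For the same reason, each monomial field above is the product of an invariant monomial and one of finitely many such fields $V_k$. By Borel's lemma with parameters, there are smooth functions $g_k$ such that
\[
X_0=\sum_kg_k\bigl(w,Q(v)\bigr)V_k
\]
differs from $X$ by a term which is flat along $C$. This field commutes with $\ft_h$. After averaging over $\T$ it commutes with $\ft$, and $X-X_0$ is still flat along $C$.

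Lemma~\ref{lem:flat} now conjugates $X$ to $X_0$ by a map which preserves $(*)$. In the new coordinates $X$ commutes with $\ft$, and in particular with $X^s$. The assertions about $X_i$ and $F_j$ follow from $(*)$, since $X^s-Z\in\ft_e$.

Suppose finally that $X$ and the $X_i$ preserve a symplectic form $\omega$. Return to the coordinates in which $(*)$ was first obtained. The constant form $\omega_0=\omega(O)$ is preserved by $\T$ and $Z$. Let $\beta$ be the primitive of $\omega-\omega_0$ given by the radial homotopy formula, and define Moser's vector field $W_\theta$ by
\[
\iota_{W_\theta}\bigl(\omega_0+\theta(\omega-\omega_0)\bigr)=-\beta .
\]
The homotopy formula commutes with linear maps and preserves flatness along $C$. So $W_\theta$ is $\T$-invariant, vanishes to second order at $O$, and $[Z,W_\theta]$ is flat along $C$. Its flow preserves $C$, and changes $Z$ only by a term which is flat along $C$. We thus arrange that $\omega=\omega_0$ while keeping $(*)$.

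Let $H$ be a Hamiltonian of $X$. The form $dH$ is invariant, so $H$ is $\T$-invariant and $Z(H)$ is flat along $C$. As before, $H$ differs by a term flat along $C$ from a $\ft$-invariant function $H_0$, namely the average over $\T$ of some $g(w,Q(v))$. We take for $X_0$ the Hamiltonian vector field of $H_0$, and use the symplectic case of Lemma~\ref{lem:flat}. A linear change of coordinates puts $\omega_0$ in standard form. This proves Theorem~\ref{thm:main}. Theorem~\ref{thm:ham} is the case where $X$ and the $X_i$ are the Hamiltonian vector fields of $H$ and the $F_i$. \qed

\begin{Remark}
The proof gives more than was stated. The normal form of $X$ commutes with the whole algebra $\ft$, and the compact torus $\T$ preserves the whole system exactly.
\end{Remark}

\section{The role of the saturation condition}\label{sec:role}

\subsection{Two cases where it is automatic}

\begin{cor}\label{cor:auto}
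Assume conditions i) and ii) of Theorem~\ref{thm:main}.
\begin{enumerate}
\item[a)] If $q=0$, then iii) holds, so $X$ has a smooth normalization.
\item[b)] If $p=1$, $X_1=X$ and $X^s\neq0$, then iii) holds, and in some smooth coordinates $X=fX^s$ with $X^s(f)=0$ and $f(O)=1$.
\end{enumerate}
\end{cor}

Part b) is the main theorem of \cite{Z17} without its hypothesis on the differentials of the first integrals at $O$. That hypothesis was shown there to be redundant for $n=2$, and conjectured to be redundant for all $n$.

\begin{proof}
a) An irreducible $h$ cannot divide $dh$, which has lower order.

b) Suppose that $\hat X=hV$ with $h$ irreducible. The linear part $V(O)\otimes dh(O)$ of $X$ is not nilpotent, so $V(h)$ is a unit. Choose formal coordinates with $h=x_1$ in which $V$ is a multiple of $\partial_{x_1}$. The $\hat F_j$ do not depend on $x_1$, so $x_1$ does not divide $dx_1\wedge d\hat\bF$. This proves iii).

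By Lemma~\ref{lem:division}, each element of $\ft$ is a formal multiple of $X$, and hence a constant multiple of the linear part of $X$. So $\ft=\R X^s$, and either $X^s\in\ft_e$ or $X^s=Z$. In the first case, Proposition~\ref{prop:ell} and Bochner's linearization give the result.

In the second case, use the coordinates of Proposition~\ref{prop:hyp}. By construction $X$ vanishes on $C$. At each point of $C$, $Z$ is a formal symmetry, so it is the product of $X$ and an invariant series. This series is a unit, since $Z$ has a non-zero linear part. Consequently, in the ring $C^\infty(C)[[v]]$, the function $X(v_1)$ is divisible by $Z(v_1)$, the quotient is $Z$-invariant, and $X$ is the product of this quotient and $Z$. Realize the quotient by a function $f=g(w,Q(v))$, and apply Lemma~\ref{lem:flat} with $X_0=fZ$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:counter}}
The idea of creating hyperbolic orbits near a nonresonant elliptic point, while keeping smooth integrability, is due to Miranda and Zung \cite[Proposition~5.1]{MZ}. As they point out, their first integrals are very degenerate. Here we must keep the Taylor series independent.

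Let $(I_j,\theta_j)$ be action-angle coordinates, and put $J=I_1-I_2$. Choose a smooth function $\beta(s)$ such that $\beta-\alpha$ is flat at $0$ and $\beta$ equals a positive rational number $\alpha_m$ near $s=1/m$, for each $m\geq1$. Put
\[
L=I_1+\beta(I_1+I_2)I_2 .
\]
For each $m$, let $(k_1,k_2)$ be a primitive integer vector with $k_1+\alpha_mk_2=0$, and put $\psi_m=k_1\theta_1+k_2\theta_2$. Note that $k_1\neq k_2$. Let $g_m(I_1,I_2)$ be a smooth function equal to $L$ near the point $I_1=I_2=1/(2m)$. We take its support in a small neighborhood of this point on which $\beta=\alpha_m$, and we take these supports disjoint. If $\delta_m>0$ decreases fast enough, the functions
\[
G=J^2+\sum_m\delta_mg_m\cos\psi_m,\qquad H=L+G
\]
are smooth and have the stated Taylor series. They are in involution, because $\{L,\psi_m\}=0$ on the support of $g_m$.

Near the torus $I_1=I_2=1/(2m)$, the flow of $H$ satisfies
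\[
\dot L=0,\qquad\dot\psi_m=2(k_1-k_2)J,\qquad\dot J=\delta_m(k_1-k_2)L\sin\psi_m .
\]
So the cylinder $J=\psi_m=0$ consists of periodic orbits $\gamma_L$, with multipliers $1,1,\lambda,\lambda^{-1}$, where $\lambda>1$. Their positive exponent $|k_1-k_2|\sqrt{2\delta_mL}$ is strictly increasing in $L$. Since the origin is a saddle in the $(J,\psi_m)$-plane, every periodic orbit contained in a small neighborhood of $\gamma_L$ lies on the cylinder.

Suppose that $X=X_H$ commutes with $X^s$ in some smooth coordinates. Then it commutes with the closure of the flow of $X^s$, which is the standard torus $\T^2$ because $\alpha$ is irrational. Take $m$ large. An element of $\T^2$ near the identity sends $\gamma_L$ to a nearby periodic orbit with the same exponents, that is, to itself.

A point $x\in\gamma_L$ is therefore fixed by one of the two coordinate circles of $\T^2$. This circle splits $T_x\R^4$ into a fixed plane and a rotated plane, and it commutes with the monodromy of $\gamma_L$. The fixed plane contains $X(x)$, so it carries one of the multipliers $1$. The two multipliers on the rotated plane must have equal modulus. But no two of the numbers $1,\lambda,\lambda^{-1}$ do. \qed

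\subsection{Simultaneous normalization}
If all eigenvalues of $X$ lie on the imaginary axis, then $C=\R^n$, and Theorem~\ref{thm:main} makes $X^s$ an exact symmetry of the system, as in the analytic case. In general this cannot be achieved, even under the saturation condition.

\begin{prop}
There is a system on $\R^7$ which satisfies i)--iii) and for which $X^s$ is not a symmetry in any smooth coordinate system.
\end{prop}

\begin{proof}
Use coordinates $(\xi,\eta,u,x_1,x_2,y_1,y_2)$. The functions $\varepsilon=\exp(-1/(\xi\eta)^2)$ and $\ell=\varepsilon\log|\xi|$, extended by zero, are smooth and flat at $O$. Put $Z=\xi\partial_\xi-\eta\partial_\eta$, $V=x_1\partial_{y_1}+x_2\partial_{y_2}$, and
\[
X=X_1=Z+uV,\qquad X_2=(1+\ell)V+\varepsilon\,\partial_u .
\]
Since $Z(\ell)=\varepsilon$, these fields commute and have the first integrals
\[
\xi\eta,\qquad x_1,\qquad x_2,\qquad x_1y_2-x_2y_1,\qquad(1+\ell)x_1u-\varepsilon y_1 .
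\]
The Taylor series of these functions are independent, and the coefficients of $\hat\bX=Z\wedge V$ have no common factor. So i)--iii) hold.

Suppose that in some coordinates $X^s$ is a symmetry, and call this vector field $S$. Its Taylor series is the semisimple part of $\hat X$, namely $Z=\hat X_1-u\hat X_2$. Where $\xi\eta\neq0$, the fields $X_1,X_2$ are independent, and $S=Y_a$ with $a$ smooth and invariant. By \eqref{eq:division}, for $j=1,2$ the tuple $f_j\cdot\bigl(a-(1,-u)\bigr)$ is the restriction of a smooth tuple which is flat at $O$. By Lemma~\ref{lem:estimate}, $\partial_ua_2$ tends to $-1$ at $O$. But at the points where $x_1=x_2=0$ and $\xi\eta\ne0$, the equation $X_2(a_2)=0$ says that $\partial_ua_2=0$.
\end{proof}

\begin{Remark}
This example is degenerate. It does not contradict the conjecture of \cite{Z15} (see also \cite{Z26}) on the simultaneous geometric linearization of nondegenerate systems, which we do not address here beyond Corollary~\ref{cor:auto}.
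\end{Remark}

\begin{Remark}
Condition iii) is automatic for $q=0$, and cannot be omitted for $p=q=2$. We do not know whether it can be omitted for $q=1$.
\end{Remark}

\end{document}
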